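\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}
\newlist{items}{enumerate}{1}
\setlist[items]{label=(\alph*),noitemsep,topsep=0pt}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kbar}{\overline{k}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}

\title{A doubly exponential bound in the Ax--Kochen theorem}
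\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every form of degree $d$ in more than $d^2$ variables over a $p$-adic field has a nontrivial zero once $p>d^{2^{d^2+1}}$, and we obtain a similar bound for systems of forms. The previous bound for general $d$, due to Brown, is a tower of seven exponentials. The proof makes no use of a transfer from $\F_p((t))$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{para}{\bf Artin's conjecture.}
Let $K$ be a finite extension of $\Q_p$. Artin's conjecture asserts that forms of degrees $d_1,\dots,d_r$ in $n$ variables over $K$ have a common nontrivial zero whenever $n>d_1^2+\dots+d_r^2$. It fails for a single quartic form over $\Q_2$ (see \cite{Te}). However, Ax and Kochen \cite{AK} showed that for every $d$ there is a number $p_0(d)$ such that the conjecture holds for a form of degree $d$ over $\Q_p$ when $p>p_0(d)$.

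Their argument transfers Lang's theorem on $\F_p((t))$ (see \cite{La}) through an ultraproduct, and gives no value for $p_0(d)$. Cohen \cite{Co} made the transfer effective, and in 1978 Brown \cite{Br} obtained the value
\begin{equation}\label{eq:brown}
2^{2^{2^{2^{2^{d^{11^{4d}}}}}}}
\end{equation}
(we quote it from \cite{HB1}). Later Denef \cite{De1,De2} found two geometric proofs of the theorem, without explicit bounds.

Small values of $p_0(d)$ are known for $d\leq 3$ and for $d=5,7,11$ (see \cite{LY,Wo}). For $r$ quadratic forms it is enough that the residue field has more than $(2r)^r$ elements (see \cite{HB2}). These results are proved by finding a smooth point on the reduction of a minimal model. As explained in \cite{HB1}, for a single form that method is confined to the degrees just listed. In every other degree, starting with $d=4$, the best bound known to us is \eqref{eq:brown}.
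\end{para}

\begin{para}{\bf Goal.}
We replace the seven exponentials in \eqref{eq:brown} by two. The new bound applies to all finite extensions of $\Q_p$, however ramified, and to systems of arbitrary degrees.
\end{para}

\begin{theorem}[Theorem \ref{thm:main}]
Let $K$ be a finite extension of $\Q_p$.
\begin{items}
\item If $p>d^{2^{d^2+1}}$, then every form of degree $d$ over $K$ in more than $d^2$ variables has a nontrivial zero.
\item Let $\theta=d_1^2+\dots+d_r^2$. If $p>(d_1\cdots d_r)^{2^{\theta-r+2}}$, then any forms of degrees $d_1,\dots,d_r$ over $K$ in more than $\theta$ variables have a common nontrivial zero.
\end{items}
\end{theorem}

We do not claim that this is the true order of growth. Whether a singly exponential or a polynomial bound holds remains open.

The earlier proofs treat all forms of degree $d$ at once, so they work over the space of coefficients, whose dimension is exponential in $d$. We treat one form at a time, in two steps. The first step produces points over unramified extensions. It holds for every $p$, and no quantitative information from it is needed.

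\begin{theorem}[Theorem \ref{thm:unram}]\label{intro:unram}
Let $X\subset\PP^{n-1}_K$ be a smooth complete intersection of multidegree $(d_1,\dots,d_r)$ with $n>\theta$. Then $X$ has a point over every unramified extension of $K$ of sufficiently large degree.
\end{theorem}

The second step descends such a point to $K$. It applies to arbitrary smooth projective varieties, and it is the only source of the bound on $p$.

\begin{theorem}[Theorem \ref{thm:descent}]\label{intro:descent}
Let $X$ be a smooth, geometrically irreducible, projective variety over $K$ of dimension $s\geq1$ and degree at most $D$, where $D\geq 2$. Assume that $p>D^{2^{s+2}}$. If $X$ has a point over an unramified extension whose degree has no prime factor smaller than $D^{2^{s+1}}$, then $X(K)\neq\emptyset$.
\end{theorem}

\begin{para}{\bf The method.}
Let $\pi$ be a uniformizer of $K$.
\begin{items}
\item The solutions of our equations modulo a power of $\pi$ form a variety over the residue field, their Greenberg transform (see \cite{Gr}). For Theorem \ref{intro:unram} we need a geometrically irreducible subvariety of it of small codimension. We adjoin a variable $y$, consider solutions modulo a high power of $y$, and call a subvariety \emph{critical} if the largest families of such solutions have high contact with it. Letting two points of the $y$-line collide, we see that a critical subvariety meets its Frobenius conjugate in a critical subvariety. So a minimal one is defined over the residue field. Division by $y$ bounds its codimension.
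\item For Theorem \ref{intro:descent}, we use iterated discriminants to place the given point on a smooth formal scheme whose generic fibre maps to $X$. Its special fibre is a tower of tame covers of punctured lines, with degrees and numbers of punctures bounded in terms of $s$ and $D$. A rational point on the tower is then found one curve at a time.
\end{items}
\end{para}

\begin{para}{\bf Relation to earlier techniques.}
\begin{items}
\item Critical subvarieties play the role of log canonical centres, which Koll\'ar \cite{Ko} used to find geometrically irreducible subvarieties of Fano hypersurfaces in characteristic zero. Their definition is modelled on Musta\c{t}\u{a}'s jet formula for the log canonical threshold (see \cite{Mu}). Lemma \ref{lem:critical}(c) is a counterpart of Kawamata's lemma on intersections of centres (see \cite{Ka}), and Lemma \ref{lem:critical}(d) is a counterpart of the codimension bound of de Fernex, Ein and Musta\c{t}\u{a} (see \cite{dFEM}). Our proofs are dimension counts and need neither resolution of singularities nor vanishing theorems.
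\item Families of Witt vector rings depending on a Teichm\"uller parameter were used by Bando \cite{Ba}. Nissan and Varshavsky \cite[Appendix A]{NV} compare the fibres of the resulting families of jet spaces by means of the zero section and the scaling action, and Proposition \ref{prop:collision} uses this device. Their family changes the characteristic of the ring, whereas ours moves a point of the $y$-line, as in the fusion construction of Beilinson and Drinfeld.
\item The descent combines Jung's method of iterated projections with a formal version of the cell decompositions of Cohen \cite{Co} and Pas \cite{Pa}. The towers that appear are variants of M.~Artin's good neighbourhoods (see \cite[Exp.~XI]{SGA4}).
\end{items}
\end{para}

\begin{para}{\bf Organization of the paper.}
\begin{items}
\item Sections \ref{sec:witt} and \ref{sec:arcs} contain generalities on truncated Witt vectors, arcs and contact orders.
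\item In Section \ref{sec:critical} we study critical cones, and in Section \ref{sec:unram} we deduce Theorem \ref{intro:unram}.
\item In Section \ref{sec:descent} we prove Theorem \ref{intro:descent}, using a one-variable statement that is established in Section \ref{sec:step}.
\item In Section \ref{sec:main} we combine the two steps.
\item In Appendix \ref{app:towers} we find rational points on towers of punctured lines over a finite field.
\end{items}
\end{para}

\section{Truncated Witt vectors}\label{sec:witt}

\begin{para}{\bf Notations.}
\begin{items}
\item Throughout, $K$ is a finite extension of $\Q_p$ with ring of integers $\OO$, uniformizer $\pi$ and residue field $k=\F_q$. The valuation $v$ on $\overline K$ is normalized by $v(\pi)=1$.
\item We write $K_\ell$ for the unramified extension of $K$ of degree $\ell$, and $\OO_\ell$ for its ring of integers.
\end{items}
\end{para}

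\begin{para}\label{par:digits}{\bf Digits.} Fix an integer $M\geq1$.
\begin{items}
\item For a perfect $k$-algebra $Q$, set $W_{\OO,M}(Q):=(W(Q)\otimes_{W(k)}\OO)/\pi^M$. Every element of this ring is uniquely of the form $\sum_{j<M}[b_j]\pi^j$, where $b_j\in Q$ and $[\,\cdot\,]$ is the Teichm\"uller lift. We call the $b_j$ its \emph{digits}. Multiplication by $[b]$ multiplies every digit by $b$.
\item A \emph{perfect polynomial} is an element of $\kbar[z_1^{1/p^\infty},\dots,z_N^{1/p^\infty}]$. By functoriality in $Q$, the digits of a polynomial expression with coefficients in $\OO$ are perfect polynomials in the digits of its arguments.
\item Set $A:=W_{\OO,M}(\kbar)$. Using digits, we identify $A^N$ with $\kbar^{NM}$ and give it the Zariski topology.
\item The map $b\mapsto b^q$ of $\kbar$ induces an $\OO$-algebra automorphism $\sigma$ of $A$. It raises each digit to the power $q$, so it acts on $A^N$ by a homeomorphism.
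\end{items}
\end{para}

\begin{para}\label{par:dim}{\bf Dimension theory.}
A \emph{morphism} $\kbar^N\to\kbar^{N'}$ is a map given by perfect polynomials. It becomes a polynomial map after composition with a power of the coordinatewise Frobenius, which is a homeomorphism. Hence morphisms are continuous, and the following standard facts hold for an irreducible closed set $C\subset\kbar^N$.
\begin{items}
\item If perfect polynomials $h_1,\dots,h_l$ have a common zero on $C$, then their zero set in $C$ has dimension at least $\dim C-l$.
\item If a morphism maps $C$ into a closed set $T$, then each nonempty fibre of $C\to T$ has dimension at least $\dim C-\dim T$.
\end{items}
The dimension of a reducible closed set is the largest dimension of a component.
\end{para}

\begin{para}{\bf Cones.}
A \emph{cone} in $A^N$ is a nonempty closed subset that is stable under multiplication by $[b]$ for all $b\in\kbar$. In terms of digits this is a cone in the usual sense. So every cone contains $0$, its ideal is homogeneous, and its irreducible components are cones. Finite unions and intersections of cones are cones.
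\end{para}

\section{Arcs and contact orders}\label{sec:arcs}

\begin{para}{\bf Cylinders.} Fix an integer $n\geq 1$.
\begin{items}
\item An \emph{arc} is an element $x=x(y)$ of $A[y]^n$. We identify $(A[y]/y^N)^n$ with the set of arcs of degree less than $N$, and hence with $A^{nN}$.
\item A \emph{cylinder of level $N$} is the preimage $C\subset A[y]^n$ of a cone $C_N\subset (A[y]/y^N)^n$. It is then a cylinder of every higher level. We define $\codim C$ as the codimension of $C_N$, which does not depend on $N$.
\end{items}
\end{para}

\begin{para}{\bf Contact orders.}
Let $Q=\kbar[t^{1/p^\infty}]$, with its $t$-adic valuation $\ord_t$. For an arc $x$, denote by $z(x)\in Q^{nM}$ the vector of digits of $x([t])\in W_{\OO,M}(Q)^n$. For a cone $T\subset A^n$ with ideal $I(T)\subset\kbar[z_1,\dots,z_{nM}]$, set
\[
\ord_T(x):=\min_{g\in I(T)}\ord_t g(z(x))\in[0,\infty].
\]
The minimum can be computed on any set of generators of $I(T)$.
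\end{para}

\begin{lemma}\label{lem:ord}
Let $T,T'\subset A^n$ be cones.
\begin{items}
\item For every real number $\nu$, the set $\{\ord_T\geq\nu\}$ is a cylinder.
\item If $\ord_T(x)>0$, then $x(0)\in T$.
\item There is an integer $e_T\geq1$ such that $\ord_T(x)\geq\ord_T(yx)-e_T$ for all $x$.
\item If $T$ is the zero set of perfect polynomials $h_1,\dots,h_l$, then there is $c>0$ such that $\ord_T(x)\geq c\min_i\ord_th_i(z(x))$ for all $x$. In particular, $\ord_{T\cap T'}\geq c\min(\ord_T,\ord_{T'})$ for some $c>0$.
\item We have $\ord_{T\cup T'}\leq\ord_T+\ord_{T'}$.
\item We have $\ord_{\sigma T}(\sigma x)=\ord_T(x)$, where $\sigma$ acts on the coefficients of $x$.
\end{items}
\end{lemma}

\begin{proof}
(a) Choose $j$ such that the digits of a sum are polynomials in the $p^j$-th roots of the digits of the summands. If $x\equiv x'\bmod y^N$, then all digits of $x([t])-x'([t])$ are divisible by $t^N$. Therefore $z(x)\equiv z(x')\bmod t^{N/p^j}$. So for $N\geq p^j\nu$ the condition $\ord_T(x)\geq\nu$ depends only on $x\bmod y^N$.

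For $x$ of degree less than $N$, the element $g(z(x))$ is a perfect polynomial in $t$ and in the digits of the coefficients of $x$. Our condition says that its coefficients at the powers of $t$ below $t^\nu$ vanish, so it is closed. It defines a cone, because $z([b]x)=bz(x)$ and $I(T)$ is generated by forms of positive degree.

(b) Apply the homomorphism $Q\to\kbar$ that sends $t$ to $0$.

(c) We have $z(yx)=tz(x)$. So we can take for $e_T$ any positive bound for the degrees of a set of homogeneous generators of $I(T)$.

(d) For large $j$ the $h_i^{p^j}$ are polynomials, and by the Nullstellensatz the ideal they generate contains a power of $I(T)$. For the second assertion, note that generators of $I(T)$ and $I(T')$ together cut out $T\cap T'$.

(e) This follows from the inclusion $I(T)I(T')\subset I(T\cup T')$.

(f) Apply the automorphism of $Q$ that acts by $b\mapsto b^q$ on $\kbar$ and fixes $t$. It preserves $\ord_t$ and takes $z(x)$ to $z(\sigma x)$. The ideal $I(\sigma T)$ is obtained from $I(T)$ by raising coefficients to the power $q$.
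\end{proof}

\section{Critical cones}\label{sec:critical}

\begin{para}\label{par:setup}{\bf Notations.}
\begin{items}
\item Let $F_1,\dots,F_r\in\OO[x_1,\dots,x_n]$ be forms of degrees $d_1,\dots,d_r\geq1$, and let $\theta=\sum d_i^2$. Fix an integer $a\geq1$, and take $M=a\max d_i$.
\item Consider the cone
\[
Z:=\{x\in A^n\mid F_i(x)\in\pi^{ad_i}A\text{ for all }i\}.
\]
\item For an integer $m\geq0$, consider the cylinder
\[
J_m:=\{x\in A[y]^n\mid F_i(x)\in(\pi^{ad_i},y^{md_i})\text{ for all }i\}.
\]
\item For a cone $T\subset A^n$ and a real number $\nu$, set
\[
\kappa(m):=\codim J_m,\qquad \kappa_T(m,\nu):=\codim\big(J_m\cap\{\ord_T\geq\nu\}\big).
\]
Clearly $\kappa_T(m,\nu)\geq\kappa(m)$.
\item The cylinder $J_m$ contains $0$ and is defined by the vanishing of $\sum_i(ad_i)(md_i)=ma\theta$ digits. By \ref{par:dim}(a), we get
\[
\lambda:=\liminf_{m\to\infty}\frac{\kappa(m)}{m}\leq a\theta.
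\]
\end{items}
\end{para}

This section is devoted to the following result.

\begin{theorem}\label{thm:cone}
There is an irreducible cone $T\subset Z$ with $\sigma T=T$, whose codimension in $A^n$ is at most $a\theta$.
\end{theorem}

We begin with two estimates for the numbers $\kappa_T(m,\nu)$.

\begin{proposition}\label{prop:collision}{\bf Collision of two points.}
For all cones $T,T'\subset A^n$, all $m$ and all $\nu$, we have
\[
\codim\big(J_{2m}\cap\{\ord_T\geq\nu\}\cap\{\ord_{T'}\geq\nu\}\big)\leq\kappa_T(m,\nu)+\kappa_{T'}(m,\nu).
\]
\end{proposition}

\begin{proof}
Set $C=J_m\cap\{\ord_T\geq\nu\}$ and $C'=J_m\cap\{\ord_{T'}\geq\nu\}$. Choose $N\geq m\max d_i$ such that $\{\ord_T\geq\nu\}$ and $\{\ord_{T'}\geq\nu\}$ have level $N$. Then $C$ and $C'$ have level $N$, and the cylinder in the statement has level $2N$.

Let $V\simeq A^{2nN}$ be the set of arcs of degree less than $2N$. Let $E\subset V\times\kbar$ be the set of pairs $(x,\tau)$ such that
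\[
\ord_T(x)\geq\nu,\qquad \ord_{T'}\big(x(y+[\tau])\big)\geq\nu,
\]
\[
F_i(x)\in\big(\pi^{ad_i},\,y^{md_i}(y-[\tau])^{md_i}\big)\quad\text{for all }i.
\]
The first two conditions are closed by Lemma \ref{lem:ord}(a). The last one says that the remainder of $F_i(x)$ on division by a monic polynomial is divisible by $\pi^{ad_i}$, so it is closed too. Hence $E$ is closed. Its fibre $E_0$ over $\tau=0$ is the cone in $V$ that defines the cylinder in the statement.

Consider the morphism
\[
\phi\colon V\times\kbar\to(A[y]/y^N)^n\times(A[y]/y^N)^n\times\kbar,\qquad (x,\tau)\mapsto\big(x(y),\,x(y+[\tau]),\,\tau\big).
\]
For an indeterminate $u$, the polynomials $y^N$ and $(y-u)^N$ generate the unit ideal of $\Z[u^{\pm1}][y]$. By the Chinese remainder theorem, $\phi$ is bijective over $\tau\neq0$, and its inverse is given by a matrix of integral Laurent polynomials in $[\tau]$. So $\phi$ is a homeomorphism over $\tau\neq0$. For the same reason, if $\tau\neq0$, then $(x,\tau)\in E$ if and only if $x(y)\in C$ and $x(y+[\tau])\in C'$.

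Let $H\subset C_N$ and $H'\subset C'_N$ be components of largest dimension. Then
\[
E^\circ:=\phi^{-1}(H\times H'\times\kbar^\times)
\]
is an irreducible locally closed subset of $E$ of dimension $\dim H+\dim H'+1$. Since $H$ and $H'$ are cones, $E^\circ$ contains $\{0\}\times\kbar^\times$, so its closure contains $(0,0)$. Applying \ref{par:dim}(a) to this closure and the function $\tau$, we get $\dim E_0\geq\dim H+\dim H'$. As $\dim V=2nNM$, this is the required inequality.
\end{proof}

\begin{proposition}\label{prop:division}{\bf Division by $y$.}
For every cone $T\subset A^n$, every $m\geq1$ and every $\nu>0$, we have
\[
\kappa_T(m-1,\nu-e_T)\leq\kappa_T(m,\nu)-\codim T.
\]
\end{proposition}

\begin{proof}
Set $C=J_m\cap\{\ord_T\geq\nu\}$ and $C'=J_{m-1}\cap\{\ord_T\geq\nu-e_T\}$, and choose $N$ such that both have level $N$. Let $H$ be a component of $C_{N+1}$ of largest dimension.

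By Lemma \ref{lem:ord}(b), the morphism $x\mapsto x(0)$ maps $H$ into $T$. Its fibre over $0$ contains $0$, so by \ref{par:dim}(b) this fibre has dimension at least $\dim H-\dim T$. Its elements have the form $yx'$ with $\deg x'<N$. Since $F_i(yx')=y^{d_i}F_i(x')$, we have $x'\in J_{m-1}$, and then $x'\in C'$ by Lemma \ref{lem:ord}(c). Therefore
\[
\codim C'\leq nNM-\dim H+\dim T=\codim C-(nM-\dim T).\qedhere
\]
\end{proof}

\begin{definition}
A cone $T\subset A^n$ is called \emph{critical}, if there is $\epsilon>0$ such that
\[
\liminf_{m\to\infty}\frac{\kappa_T(m,\epsilon m)}{m}=\lambda.
\]
Note that the left-hand side is always at least $\lambda$.
\end{definition}

\begin{lemma}\label{lem:critical}
\begin{items}
\item The cone $Z$ is critical.
\item If a union of two cones is critical, then so is one of them.
\item If $T$ is critical, then so is $T\cap\sigma T$.
\item If $T$ is critical, then $\codim T\leq\lambda$.
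\end{items}
\end{lemma}

\begin{proof}
(a) The cone $Z$ is the zero set of the first $ad_i$ digits of the $F_i$, viewed as perfect polynomials. If $x\in J_m$, then $F_i(x([t]))$ is a multiple of $[t^m]$ modulo $\pi^{ad_i}$, so its first $ad_i$ digits are divisible by $t^m$. By Lemma \ref{lem:ord}(d), there is $c>0$ such that $J_m\subset\{\ord_Z\geq cm\}$ for all $m$. Thus $\kappa_Z(m,cm)=\kappa(m)$.

(b) By Lemma \ref{lem:ord}(e), we have
\[
\kappa_{T\cup T'}(m,\epsilon m)\geq\min\big(\kappa_T(m,\epsilon m/2),\,\kappa_{T'}(m,\epsilon m/2)\big).
\]

(c) The homeomorphism $\sigma$ preserves $J_m$, because the $F_i$ have coefficients in $\OO$. So $\kappa_{\sigma T}=\kappa_T$ by Lemma \ref{lem:ord}(f). By Lemma \ref{lem:ord}(d) and Proposition \ref{prop:collision}, there is $c>0$, independent of $m$, such that
\[
\kappa_{T\cap\sigma T}(2m,c\epsilon m)\leq2\kappa_T(m,\epsilon m).
\]
Hence $T\cap\sigma T$ satisfies the definition with $c\epsilon/2$ in place of $\epsilon$.

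(d) Let $\epsilon$ be as in the definition, and fix $0<\epsilon'<\min(1,\epsilon/e_T)$. For $j=\lfloor\epsilon'm\rfloor$ we have $j<m$ and $je_T<\epsilon m$. So Proposition \ref{prop:division} can be applied $j$ times, and it gives
\[
\kappa(m-j)\leq\kappa_T(m-j,\epsilon m-je_T)\leq\kappa_T(m,\epsilon m)-j\codim T.
\]
Divide by $m$, and let $m\to\infty$ along a sequence on which $\kappa_T(m,\epsilon m)/m\to\lambda$. By the definition of $\lambda$, the lower limit of $\kappa(m-j)/m$ is at least $(1-\epsilon')\lambda$. We obtain $(1-\epsilon')\lambda\leq\lambda-\epsilon'\codim T$, as needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
By Lemma \ref{lem:critical}(a) and noetherianity, there is a minimal critical cone $T\subset Z$. It is irreducible by part (b). Part (c) and minimality give $T\subset\sigma T$, and equality holds because both sets are irreducible of the same dimension. Finally, $\codim T\leq\lambda\leq a\theta$ by part (d) and \ref{par:setup}(e).
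\end{proof}

\section{Points over unramified extensions}\label{sec:unram}

\begin{para}{\bf Nonsingular systems.}
We call a system of forms $F_1,\dots,F_r$ over $K$ \emph{nonsingular}, if its Jacobian matrix has rank $r$ at every nonzero common zero over $\overline K$. Equivalently, the system defines a smooth complete intersection.
\end{para}

\begin{theorem}\label{thm:unram}
A nonsingular system of forms of degrees $d_1,\dots,d_r$ over $K$ in $n>\theta$ variables has a nontrivial zero over $K_\ell$ for all sufficiently large $\ell$.
\end{theorem}

\begin{proof}
We may assume that the $F_i$ have coefficients in $\OO$. By the Nullstellensatz, there are $c,N\geq0$ such that all $\pi^cx_j^N$ lie in the ideal of $\OO[x_1,\dots,x_n]$ generated by the $F_i$ and the $r\times r$ minors of the Jacobian matrix.

Suppose that $x'\in\OO_\ell^n$ is nonzero modulo $\pi$ and that
\begin{equation}\label{eq:hensel}
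v(F_i(x'))\geq2c+1\quad\text{for all }i.
\end{equation}
Then some minor has valuation at most $c$ at $x'$. By Hensel's lemma, the system has a zero in $\OO_\ell^n$ that is congruent to $x'$ modulo $\pi$, hence nontrivial. It remains to find such an $x'$.

Take $a=n(2c+1)$ and $b=\theta(2c+1)+1$. Since $\theta\leq n-1$, we have $a-(b-1)\geq2c+1$, and in particular $b\leq M$. Let $T$ be the cone given by Theorem \ref{thm:cone}. The set $\pi^bA^n$ has codimension $nb>a\theta$, so $T\smallsetminus\pi^bA^n$ is nonempty. Being irreducible and $\sigma$-stable, it is the set of $\kbar$-points of a geometrically irreducible variety over $k$. By the Lang--Weil theorem \cite{LW}, such a variety has an $\F_{q^\ell}$-point for all large $\ell$.

This point is the reduction of a vector $\pi^jx'\in\OO_\ell^n$, where $j\leq b-1$ and $x'$ is nonzero modulo $\pi$. As it lies in $Z$, we get $v(F_i(x'))\geq d_i(a-j)\geq2c+1$, which is \eqref{eq:hensel}.
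\end{proof}

\section{Charts and descent of points}\label{sec:descent}

\begin{definition}
A \emph{chart} is a $\pi$-adically complete flat $\OO$-algebra $R$ such that $R/\pi$ is a smooth $k$-algebra and a domain.
\end{definition}

\begin{para}\label{par:charts}{\bf Properties of charts.} Let $R$ be a chart.
\begin{items}
\item The ring $R$ is a regular noetherian domain, and $\pi$ is a prime element in its Jacobson radical. Hence the units of $R[1/\pi]$ are the elements of $\pi^{\Z}R^\times$.
\item Reduction modulo $\pi$ identifies finite \'etale $R$-algebras with finite \'etale $R/\pi$-algebras. The connected ones are charts.
\item If $h\in R[u]$ is monic, then the $\pi$-adic completion $R\langle u,1/h\rangle$ of $R[u,1/h]$ is a chart.
\item Each $R/\pi^i$ is smooth over $\OO/\pi^i$. So every $k$-point of $\Spec R/\pi$ lifts to a homomorphism $R\to\OO$.
\end{items}
All homomorphisms below are $\OO$-linear. We extend them without comment after inverting $\pi$.
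\end{para}

The next proposition adds one coordinate to a chart. Its proof occupies Section \ref{sec:step}.

\begin{proposition}\label{prop:step}
Let $R$ be a chart, let $\alpha\colon R\to\OO_\ell$ be a homomorphism, and let $\eta\in K_\ell$. Let $P$ be a monic polynomial over $R[1/\pi]$ of degree $1\leq D<p$, whose discriminant is a unit of $R[1/\pi]$. Write $P^\alpha$ for its image over $K_\ell$. Then there is a connected finite \'etale $R$-algebra $R'$ of degree at most $D$, with an extension of $\alpha$ to a homomorphism $R'\to\OO_\ell$, such that the following holds.
\begin{items}
\item If $P^\alpha(\eta)=0$, then $P$ has a root in $R'[1/\pi]$.
\item If $P^\alpha(\eta)\neq0$, then there is a monic $h\in R'[u]$ of degree at most $D$ with unit discriminant (possibly $h=1$) with the following property. For $R'':=R'\langle u,1/h\rangle$, there are an extension $\alpha\colon R''\to\OO_\ell$ and an element $\xi\in R''[1/\pi]$ such that $\alpha(\xi)=\eta$ and $P(\xi)$ is a unit of $R''[1/\pi]$.
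\end{items}
\end{proposition}

\begin{theorem}\label{thm:descent}
Let $X\subset\PP^N_K$ be a smooth, geometrically irreducible, projective variety of dimension $s\geq1$ and degree at most $D$, where $D\geq2$. Assume that $p>D^{2^{s+2}}$, and that $X(K_\ell)\neq\emptyset$ for some $\ell$ with no prime factor smaller than $D^{2^{s+1}}$. Then $X(K)\neq\emptyset$.
\end{theorem}

\begin{proof}
For $1\leq j\leq s+1$ set $D_j=D^{2^{s+1-j}}$. Thus $D_{s+1}=D$ and $D_j=D_{j+1}^2$. The product
\[
B:=D_1\cdots D_{s+1}=D^{2^{s+1}-1}
\]
satisfies $B^2<p$.

\smallskip\noindent{\bf Step 1: iterated discriminants.}
A general linear projection defined over $K$ is a finite birational morphism from $X$ to a hypersurface of degree at most $D$ in $\PP^{s+1}_K$. It is an isomorphism over the smooth locus of this hypersurface. Hence there is an irreducible polynomial $f_{s+1}\in K[x_1,\dots,x_{s+1}]$ of degree at most $D$, such that the smooth locus of $\{f_{s+1}=0\}$ is isomorphic to a dense open subset of $X$.

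We claim that, after a linear change of variables, there are nonconstant squarefree polynomials $f_j\in K[x_1,\dots,x_j]$ for $1\leq j\leq s+1$ such that:
\begin{enumerate}[(i),noitemsep,topsep=0pt]
\item $f_j$ is monic in $x_j$, and its degree in $x_j$ equals its total degree, which is at most $D_j$;
\item for $j\leq s$, the discriminant $\disc_{x_{j+1}}f_{j+1}$ divides a power of $f_j$.
\end{enumerate}
A general linear change and a rescaling give (i) for $f_{s+1}$. Suppose that $f_{j+1}$ has been constructed. Its discriminant is nonzero, since $f_{j+1}$ is squarefree, and has degree at most $D_{j+1}(D_{j+1}-1)$. Let $f_j$ be the product of the distinct irreducible factors of $x_j\disc_{x_{j+1}}f_{j+1}$. Its degree is at most $D_j$. A general linear change of $x_1,\dots,x_j$ and a rescaling give (i) for $f_j$, and they do not affect the properties already achieved.

The variety
\[
U:=\{f_{s+1}=0,\ f_1\cdots f_s\neq0\}
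\]
is nonempty by (i) and smooth by (ii), so it is a dense open subset of $X$. Since $X$ is smooth and geometrically irreducible and has a $K_\ell$-point, the implicit function theorem shows that $X(K_\ell)$ is Zariski dense. We choose a point $(\eta_1,\dots,\eta_{s+1})\in U(K_\ell)$.

\smallskip\noindent{\bf Step 2: a chart through the point.}
We construct charts $\OO=R_0\to R_1\to\dots\to R_s$, compatible homomorphisms $\alpha\colon R_j\to\OO_\ell$, and elements $\xi_j\in R_j[1/\pi]$, such that $\alpha(\xi_j)=\eta_j$ and $f_j(\xi_1,\dots,\xi_j)$ is a unit of $R_j[1/\pi]$.

Suppose that this is done up to $j-1$. The polynomial $P_j=f_j(\xi_1,\dots,\xi_{j-1},x_j)$ over $R_{j-1}[1/\pi]$ is monic of degree at most $D_j<p$. Its discriminant is a unit: for $j=1$ it is a nonzero constant, and for $j>1$ we use (ii). Moreover, $P_j^\alpha(\eta_j)=f_j(\eta_1,\dots,\eta_j)$. For $j\leq s$ this value is nonzero, and Proposition \ref{prop:step}(b) provides $R_j$, $\alpha$ and $\xi_j$.

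For $j=s+1$ the value is zero. Proposition \ref{prop:step}(a) then provides a connected finite \'etale $R_s$-algebra $R$ of degree at most $D_{s+1}$, a homomorphism $\alpha\colon R\to\OO_\ell$, and a root $\xi_{s+1}\in R[1/\pi]$ of $P_{s+1}$. By construction,
\[
(\xi_1,\dots,\xi_{s+1})\in U(R[1/\pi]).
\]

\smallskip\noindent{\bf Step 3: a rational point on the chart.}
The schemes $Y_j=\Spec R_j/\pi$ form a tower of type $(D_1,\dots,D_s)$ in the sense of Definition \ref{def:tower}, and $Y=\Spec R/\pi$ is a connected finite \'etale cover of $Y_s$ of degree at most $D_{s+1}$. By Proposition \ref{prop:tower}(a), the number of geometric components of $Y$ is at most $B$. Frobenius permutes these components cyclically, and $\alpha$ gives an $\F_{q^\ell}$-point of $Y$, so their number divides $\ell$. By the assumption on $\ell$, the scheme $Y$ is geometrically connected.

Now Proposition \ref{prop:tower}(b) shows that $Y(k)\neq\emptyset$. By \ref{par:charts}(d), there is a homomorphism $R\to\OO$. It sends $(\xi_1,\dots,\xi_{s+1})$ to a point of $U(K)\subset X(K)$.
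\end{proof}

\section{Proof of Proposition \ref{prop:step}}\label{sec:step}

\begin{para}\label{par:abhyankar}{\bf Abhyankar's lemma.}
We use the following statement (see \cite[Exp.~XIII, \S5]{SGA1}). Let $V$ be a regular scheme, and let $\Sigma\subset V$ be a regular divisor with local equation $z$. Consider a Galois \'etale cover of $V\smallsetminus\Sigma$ whose degree $e$ is invertible on $V$, or a quotient of such a cover. Then, \'etale locally near $\Sigma$, the normalization of $V$ in the cover is a disjoint union of schemes $V[z^{1/e'}]$ with $e'\mid e$. In particular, if $z$ is a global equation, then the pullback of the cover extends to a finite \'etale cover of $V[z^{1/e}]$.
\end{para}

\begin{lemma}\label{lem:split}
There are an integer $e$ prime to $p$ and a connected Galois finite \'etale $R$-algebra $R^\sharp$, containing a primitive $e$-th root of unity, such that $P$ splits over $S[1/\pi]$, where
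\[
S:=R^\sharp[\varpi]/(\varpi^e-\pi).
\]
\end{lemma}

\begin{proof}
As the discriminant of $P$ is a unit, the splitting field of $P$ defines a Galois \'etale cover of $\Spec R[1/\pi]$. Its degree $e$ divides $D!$, so it is prime to $p$. By \ref{par:abhyankar}, the pullback of this cover extends to a finite \'etale cover of $\Spec R[\varpi]$, where $\varpi^e=\pi$. The ring $R[\varpi]$ is $\varpi$-adically complete and $R[\varpi]/\varpi=R/\pi$. So this last cover is the base change of a finite \'etale $R$-algebra. It suffices to take for $R^\sharp$ a connected Galois finite \'etale $R$-algebra that splits this algebra and contains the $e$-th roots of unity.
\end{proof}

\begin{para}\label{par:roots}{\bf The roots and their symmetries.}
\begin{items}
\item The ring $S$ is a chart over $\OO[\varpi]$. Let $w$ be the $\varpi$-adic valuation on $S[1/\pi]$, normalized by $w(\pi)=1$. Let $\rho_1,\dots,\rho_D\in S[1/\pi]$ be the roots of $P$. Their differences divide the discriminant, so by \ref{par:charts}(a),
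\begin{equation}\label{eq:diff}
\rho_i-\rho_j\in\varpi^{\Z}S^\times\qquad\text{for }i\neq j.
\end{equation}
\item The group $\Gamma=\mu_e\rtimes\Gal(R^\sharp/R)$ acts on $S$, where $\mu_e$ fixes $R^\sharp$ and multiplies $\varpi$ by roots of unity. It preserves $w$ and permutes the roots, and $\mu_e$ acts trivially on $S/\varpi$. The extension $S[1/\pi]$ of $R[1/\pi]$ is Galois with group $\Gamma$.
\item Extend $\alpha$ to a homomorphism $\alpha\colon S\to\overline K$. It takes integral values, so $v(\alpha(f))\geq w(f)$ for all $f\in S[1/\pi]$. Equality holds if $f$ is a unit of $S[1/\pi]$, and in particular for differences of roots.
\item For each $g\in\Gal(\overline K/K_\ell)$ there is a unique $\gamma\in\Gamma$ with $g\circ\alpha=\alpha\circ\gamma$. These elements $\gamma$ form a subgroup $\Delta\subset\Gamma$, and $\alpha(S^\Delta)\subset\OO_\ell$.
\item The ring $\alpha(R^\sharp)$ lies in an unramified extension of $K_\ell$, while $\alpha(\varpi)$ is an $e$-th root of the uniformizer $\pi$ of $K_\ell$. So the inertia group of $K_\ell$ maps onto $\mu_e$, and $\mu_e\subset\Delta$.
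\end{items}
\end{para}

\begin{para}\label{par:cluster}{\bf The roots nearest to $\eta$.}
Set
\[
\omega:=\max_i v(\eta-\alpha(\rho_i))\in\Q\cup\{\infty\},\qquad I:=\{i\mid v(\eta-\alpha(\rho_i))=\omega\}.
\]
\begin{items}
\item Let $i\in I$. By the ultrametric inequality and \ref{par:roots}(c), an index $j$ lies in $I$ if and only if $w(\rho_i-\rho_j)\geq\omega$. Thus $I$ is a class of a $\Gamma$-invariant equivalence relation on the roots. So its stabilizer $\Gamma_I$ has index at most $D$ in $\Gamma$.
\item Since $\eta\in K_\ell$, we have $\mu_e\subset\Delta\subset\Gamma_I$. Therefore
\[
R':=S^{\Gamma_I}=(R^\sharp)^{\Gamma_I/\mu_e}
\]
is a connected finite \'etale $R$-algebra of degree at most $D$, and $\alpha(R')\subset\OO_\ell$.
\item The mean $\rho:=|I|^{-1}\sum_{i\in I}\rho_i$ lies in $R'[1/\pi]$. Since $|I|<p$, we have $w(\rho-\rho_i)\geq\omega$ for $i\in I$, and hence $v(\eta-\alpha(\rho))\geq\omega$.
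\end{items}
If $P^\alpha(\eta)=0$, then $\omega=\infty$, the set $I$ has one element, and $\rho$ is a root of $P$. This proves part (a) of the proposition. From now on we assume that $\omega$ is finite.
\end{para}

\begin{lemma}\label{lem:nonintegral}
If $\omega\notin\Z$, then $e\omega\in\Z$ and $\rho-\rho_i\in\varpi^{e\omega}S^\times$ for all $i\in I$.
\end{lemma}

\begin{proof}
The element $\eta-\alpha(\rho)$ lies in $K_\ell$, so its valuation is strictly greater than $\omega$. Hence $v(\alpha(\rho-\rho_i))=\omega$. By \ref{par:roots}(c) and \ref{par:cluster}(c), this forces $w(\rho-\rho_i)=\omega$. So $e\omega\in\Z$, and $\rho-\rho_i=\varpi^{e\omega}f$ with $f\in S\smallsetminus\varpi S$.

Let $\gamma\in\mu_e$ act on $\varpi$ by a primitive $e$-th root of unity $\zeta$. As $\gamma$ fixes $\rho$, we have
\[
\rho_i-\gamma\rho_i=\varpi^{e\omega}(\zeta^{e\omega}\gamma f-f),\qquad \zeta^{e\omega}\gamma f-f\equiv(\zeta^{e\omega}-1)f\pmod\varpi.
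\]
Here $\zeta^{e\omega}-1$ is a unit, because $e\nmid e\omega$ and $p\nmid e$. Thus $\rho_i-\gamma\rho_i$ is a nonzero difference of roots, of valuation $\omega$. By \eqref{eq:diff}, the element $\zeta^{e\omega}\gamma f-f$ is a unit of $S$, and therefore so is $f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}(b)]
Set
\[
b:=\lceil\omega\rceil,\qquad \xi:=\rho+\pi^bu,\qquad u_0:=\pi^{-b}(\eta-\alpha(\rho)).
\]
We have $u_0\in\OO_\ell$ by \ref{par:cluster}(c).

We first define $h$. If $\omega\notin\Z$, take $h=1$. If $\omega\in\Z$, write $\rho_i=\rho+\pi^b\beta_i$ for $i\in I$, where $\beta_i\in S$. By \eqref{eq:diff}, each difference $\beta_i-\beta_j$ is either a unit of $S$ or divisible by $\varpi$. Let $\overline h=\prod(u-\beta)$, where $\beta$ runs over the distinct residues of the $\beta_i$ in $S/\varpi=R^\sharp/\pi$. This polynomial has unit discriminant and is $\Gamma_I$-invariant, so its coefficients lie in $R'/\pi$. Take for $h\in R'[u]$ a monic lift of $\overline h$.

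In the second case, the definition of $I$ gives $v(u_0-\alpha(\beta_i))=0$ for all $i\in I$. So in both cases $h^\alpha(u_0)$ is a unit of $\OO_\ell$. Hence $\alpha$ extends to $R''=R'\langle u,1/h\rangle$ by $u\mapsto u_0$, and then $\alpha(\xi)=\eta$.

It remains to show that $P(\xi)$ is a unit. The ring $S''=S\otimes_{R'}R''$ is finite and faithfully flat over $R''$, and $\varpi$ lies in its Jacobson radical. It suffices to check that each factor $\xi-\rho_j$ of $P(\xi)$ lies in $\varpi^{\Z}(S'')^\times$.
\begin{items}
\item Suppose that $j\notin I$, and choose $i\in I$. Then
\[
\xi-\rho_j=(\rho_i-\rho_j)+(\rho-\rho_i)+\pi^bu.
\]
The first term lies in $\varpi^lS^\times$ for some integer $l<e\omega$, and the other two lie in $\varpi^{l+1}S''$.
\item Suppose that $j\in I$ and $\omega\notin\Z$. Then $\xi-\rho_j=(\rho-\rho_j)+\pi^bu$ with $b>\omega$, and we apply Lemma \ref{lem:nonintegral}.
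\item Suppose that $j\in I$ and $\omega\in\Z$. Then $\xi-\rho_j=\pi^b(u-\beta_j)$. Modulo $\varpi$, the element $u-\beta_j$ divides the unit $h$, so it is a unit of $S''$.\qedhere
\end{items}
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $d_1,\dots,d_r$ be positive integers, and set $\theta=\sum d_i^2$ and $D=\prod d_i$. Let $K$ be a finite extension of $\Q_p$, where
\[
p>D^{2^{\theta-r+2}}.
\]
Then any forms of degrees $d_1,\dots,d_r$ over $K$ in $n>\theta$ variables have a common nontrivial zero over $K$. For a single form of degree $d$, the condition reads $p>d^{2^{d^2+1}}$.
\end{theorem}

\begin{proof}
The case $D=1$ is linear algebra, so assume that $D\geq2$. Setting some of the variables to zero, we may assume that $n=\theta+1$.

Since $\PP^{n-1}(K)$ is compact, the systems that have a nontrivial zero form a closed subset of the space of coefficients, for the $p$-adic topology. By Bertini's theorem, the nonsingular systems form a nonempty Zariski open subset, which is dense for the $p$-adic topology. So it suffices to treat a nonsingular system.

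Such a system defines a smooth complete intersection $X\subset\PP^{n-1}_K$ of degree $D$ and dimension $s=\theta-r\geq1$. A complete intersection of positive dimension is geometrically connected, so $X$ is geometrically irreducible. By Theorem \ref{thm:unram}, there is a prime $\ell>D^{2^{s+1}}$ with $X(K_\ell)\neq\emptyset$. As $p>D^{2^{s+2}}$, Theorem \ref{thm:descent} gives $X(K)\neq\emptyset$.
\end{proof}

\begin{remark}
For quartic forms in $17$ variables, the condition is $p>2^{262144}$. In general, the second exponential comes only from Step 1 in the proof of Theorem \ref{thm:descent}, where the degree may be squared by each of the $s$ discriminants.
\end{remark}

\appendix
\section{Rational points on towers of punctured lines}\label{app:towers}

\begin{definition}\label{def:tower}
Let $D_1,\dots,D_s$ be positive integers. A \emph{tower of type $(D_1,\dots,D_s)$} is a sequence of connected $k$-schemes
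\[
Y_s\to Y_s'\to Y_{s-1}\to\dots\to Y_1\to Y_1'\to Y_0=\Spec k
\]
such that for every $j$:
\begin{items}
\item the morphism $Y'_j\to Y_{j-1}$ is finite \'etale of degree at most $D_j$;
\item $Y_j$ is the complement in $\Aff^1\times Y_j'$ of a closed subscheme, possibly empty, that is finite \'etale of degree at most $D_j$ over $Y'_j$.
\end{items}
All these schemes are smooth over $k$.
\end{definition}

\begin{proposition}\label{prop:tower}
Consider a tower of type $(D_1,\dots,D_s)$ and a connected finite \'etale cover $Y\to Y_s$ of degree at most $\delta$. Set $B=\delta D_1\cdots D_s$.
\begin{items}
\item The scheme $Y$ has at most $B$ geometric components.
\item If $Y$ is geometrically connected and $p>B^2$, then $Y(k)\neq\emptyset$.
\end{items}
\end{proposition}

\begin{proof}
(a) A finite \'etale cover multiplies the number of geometric components by at most its degree, and passing from $Y'_j$ to $Y_j$ does not change this number.

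(b) We argue by induction on $s$. If $s=0$, then $Y=\Spec k$.

Let $s\geq1$. Set $V=\PP^1\times Y'_s$, and let $\Sigma=V\smallsetminus Y_s$. This is a divisor that is finite \'etale of degree at most $D_s+1$ over $Y'_s$. Let $\overline Y$ be the normalization of $V$ in $Y$. Since $\delta<p$, the Galois closure of $Y\to Y_s$ has degree prime to $p$, and \ref{par:abhyankar} applies. A local equation of $\Sigma$ is a relative coordinate on $V$ over $Y_s'$. It follows that $\overline Y\to Y'_s$ is a smooth proper family of curves, that $Y$ is dense in every fibre, and that every fibre is a tame cover of $\PP^1$.

Let $\overline Y\to Y^\natural\to Y'_s$ be the Stein factorization. For a smooth proper morphism, the second arrow is finite \'etale, and the first is smooth with geometrically connected fibres (see \cite[7.8.10]{EGA3}). The degree of $Y^\natural\to Y'_s$ is at most $\delta$, and $Y^\natural$ is geometrically connected, being the image of $Y$. Thus $Y^\natural$ is a geometrically connected finite \'etale cover of $Y_{s-1}$ of degree at most $\delta D_s$. By the induction hypothesis, it has a $k$-point.

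The fibre of $\overline Y$ over this point is a smooth, projective, geometrically connected curve $\overline C$ over $k$. Let $g$ be its genus, set $C=\overline C\cap Y$, and let $c\geq1$ be the number of geometric points of $\overline C\smallsetminus C$. The curve $C$ is a tame \'etale cover, of some degree $\delta'\leq\delta$, of the complement of $b\leq D_s+1$ geometric points in $\PP^1$. By the Riemann--Hurwitz formula, $2g-2+c=\delta'(b-2)$. Hence
\[
2g+c-1\leq\delta(D_s-1)+1\leq B<\sqrt q.
\]
Weil's bound $|\overline C(k)|\geq q+1-2g\sqrt q$ now gives
\[
|C(k)|\geq q+1-2g\sqrt q-c\geq q-(2g+c-1)\sqrt q>0.\qedhere
\]
\end{proof}

\end{document}
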